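\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\les}{\lessapprox}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Localized gravity waves on deep water]{Non-existence of breathers and other localized gravity waves of small amplitude on three-dimensional deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider irrotational gravity waves on three-dimensional water of infinite depth. We prove that no nonzero solution of small amplitude stays localized around a moving point for all time. The energy and the Sobolev norms may be large: it is enough that the amplitude be below a fixed negative power of one Sobolev norm. In particular, there are no fully localized breathers or envelope solitons of small amplitude, whatever their speed and their frequencies. The proof shows that a transverse moment of the momentum increases on average.
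\end{abstract}

\maketitle

\section{Introduction}

We consider the gravity water wave system
\begin{equation}\label{WW}
\begin{cases}
\partial_t\eta=G(\eta)\psi,\qquad\qquad t\ge0,\quad x=(x_1,x_2)\in\R^2,\\
\partial_t\psi=-\eta-\frac12J,
\end{cases}
\end{equation}
where
\[
J=|\nabla\psi|^2-(1+|\nabla\eta|^2)B^2,\qquad
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2}.
\]
The fluid occupies $\Omega=\{(x,y):y<\eta(t,x)\}$, and gravity is normalized to one. The velocity potential $\phi$ is the harmonic function in $\Omega$ with finite Dirichlet integral and trace $\psi$, and
\[
G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}.
\]
On the surface one has $\partial_y\phi=B$ and $\nabla_x\phi=\nabla\psi-B\nabla\eta$. This formulation is due to Zakharov \cite{Za} and to Craig and Sulem \cite{CS}. We write
\[
\Lambda=|D|^{1/2}=(-\Delta)^{1/4},\qquad u=\eta+i\Lambda\psi,
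\]
with $\psi\in\dot H^{1/2}(\R^2)$, and we call $u$ the solution. The sum of the kinetic and potential energies
\[
K=\frac12\int_\Omega|\nabla\phi|^2\,dx\,dy,\qquad V=\frac12\int\eta^2\,dx
\]
is conserved.

A basic question about the long time dynamics of \eqref{WW} is whether a wave of finite energy can travel without ever spreading. The simplest candidates are solitary waves. Craig \cite{Cr} excluded three-dimensional solitary waves of elevation, and Ifrim and Tataru \cite{IT} excluded solitary waves on two-dimensional deep water. However, the phase velocity on deep water is twice the group velocity. A wave group is therefore not steady in any frame, and the natural candidates are \emph{breathers}, that is, solutions which are periodic in time in a moving frame. In two dimensions, long-lived structures of this kind were found numerically by Dyachenko and Zakharov \cite{DZ}.

In three dimensions there are two indications that the answer is negative for small waves. The first is the global theory of Germain, Masmoudi and Shatah, and of Wu \cite{Wu}.

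\begin{TA}[\cite{GMS}]
If $u(0)$ is sufficiently small both in a Sobolev space of high order and in a weighted space, then the solution of \eqref{WW} is global and $\|u(t)\|_\infty=O(1/t)$.
\end{TA}

The second concerns wave packets
\begin{equation}\label{packet}
\eta\approx\epsilon\re\Big(A\big(\epsilon^2t,\epsilon(x_1-ct),\epsilon x_2\big)\,e^{i(kx_1-\sqrt k\,t)}\Big),\qquad c=\frac1{2\sqrt k}.
\end{equation}
After rescaling, the envelope obeys the hyperbolic Schr\"odinger equation
\begin{equation}\label{HNLS}
i\partial_tA-\partial_1^2A+\partial_2^2A=|A|^2A.
\end{equation}
This approximation goes back to \cite{Za}, and Totz \cite{To} justified it for times of order $\epsilon^{-2}$. Ghidaglia and Saut proved the following.

\begin{TB}[\cite{GS}]
Equation \eqref{HNLS} has no nonzero solution of the form $e^{i(\omega t+\xi\cdot x)}A_0(x-bt)$ with $A_0\in H^2(\R^2)$.
\end{TB}

These results leave the question open even for waves of small amplitude. The Sobolev norms of the packet \eqref{packet} are comparable to $\|A\|_2$ and do not tend to zero with $\epsilon$, so a small data theory does not reach it. Theorem B is a statement about a model. Moreover, a small wave need not be a single packet. It may contain many carrier frequencies and length scales, and components moving in opposite directions.

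Our purpose is to settle the question for all sufficiently smooth waves of small amplitude, with no ansatz and no smallness of the energy. The relevant quantity is
\begin{equation}\label{S}
S(t)=\int_\Omega(\partial_2\phi)^2\,dx\,dy+\frac14\int\eta J\,dx.
\end{equation}
Formally, $S$ is the time derivative of the moment $\int(x_2\,\eta\,\partial_2\psi+\frac12\eta\psi)\,dx$. The first term in \eqref{S} is quadratic, but it degenerates on waves that are nearly independent of $x_2$. The second term has no sign, and on such waves it can be much larger than the first. Our first result says that the sum is nevertheless positive on average. Throughout the paper $\theta=10^{-3}$.

\begin{theorem}\label{T1}
There are an integer $N$ and a constant $C_0$ with the following property. Let $M\ge2$, and let $u\in C([0,\infty):H^N(\R^2))$ be a solution of \eqref{WW} such that
\begin{equation}\label{hyp}
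\sup_{t\ge0}\|u(t)\|_{H^N}\le M,\qquad \sup_{t\ge0}\|\eta(t)\|_\infty\le M^{-40C_0}.
\end{equation}
Given $t_0\ge0$ with $u(t_0)\ne0$, put
\[
\delta=\min\{M^{-C_0},\|\partial_2u(t_0)\|_2\},\qquad T=\delta^{-2+\theta}.
\]
Then
\[
\frac1T\int_{t_0}^{t_0+T}S(t)\,dt\ge\delta^3.
\]
\end{theorem}

We say that a solution is \emph{localized} if there is a function $X:[0,\infty)\to\R^2$ for which
\begin{equation}\label{compact}
\{u(t,\cdot+X(t)):t\ge0\}\quad\text{is relatively compact in }L^2(\R^2).
\end{equation}
For a solution bounded in $H^N$, this means that $\int_{|x-X(t)|>R}|u|^2\,dx\to0$ as $R\to\infty$, uniformly in $t$. Our main result is the following.

\begin{theorem}\label{T2}
Let $N$ and $C_0$ be as in Theorem \ref{T1}. If a localized solution $u\in C([0,\infty):H^N(\R^2))$ of \eqref{WW} satisfies \eqref{hyp} for some $M\ge2$, then $u\equiv0$.
\end{theorem}

\begin{remarks}\hfill
\begin{enumerate}
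\item[a)] No rate of spatial decay is assumed, and the path $X$ is arbitrary. The constant $M$ may be as large as we like.
\item[b)] A theorem of the same type for the KP-II equation was proved by de Bouard and Martel \cite{BM}.
\end{enumerate}
\end{remarks}

\begin{theorem}\label{T3}
Let $d\ge1$, $\nu\in\R^d$, $b\in\R^2$ and $\mathbf u\in C(\T^d:H^N(\R^2))$. If $u(t,x)=\mathbf u(\nu t,x-bt)$ is a nonzero solution of \eqref{WW}, then
\[
\sup_{t,x}|\eta(t,x)|\ge\Big(2+\sup_t\|u(t)\|_{H^N}\Big)^{-40C_0}.
\]
\end{theorem}

\begin{remarks}\hfill
\begin{enumerate}
\item[a)] Breathers are the case $d=1$. The bound does not depend on $d$, $\nu$ or $b$, and there is no non-resonance condition. Thus no family of breathers that is bounded in $H^N$ can have amplitude tending to zero. This excludes exact envelope solitons with the scaling \eqref{packet}, for envelopes of any size.
\item[b)] The situation is different with surface tension. In that case fully localized waves with the amplitude and length scales of \eqref{packet} do exist on deep water \cite{BGW}.
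\item[c)] We do not treat large amplitudes or finite depth, and we do not prove that solutions satisfying \eqref{hyp} scatter.
\end{enumerate}
\end{remarks}

Let us describe the argument. The difficult case of Theorem \ref{T1} is that of very small $\|\partial_2u\|_2$. Then the wave is almost one-dimensional, and we show that it stays close to a linear wave for a time $T$. A normal form turns $\int\eta J$ into a quartic expression. Interactions between different group velocities are negligible by a bilinear estimate. What remains is a sum of self-interactions of narrow packets. Each of these is positive, because a small Stokes wave has more kinetic than potential energy.

Several ingredients are classical. The excess of kinetic energy in a Stokes wave was computed by Rayleigh \cite{Ra}, and the mean of $S$ is the transverse radiation stress of \cite{LS}. Virial and Morawetz identities for water waves appear in \cite{BO}, \cite{AIT} and \cite{AZ}. Normal forms were introduced for dispersive equations in \cite{Sh}, and the vanishing of the quadratic symbols of \eqref{WW} at zero frequency is exploited in \cite{GMS}. Bilinear refinements of the Strichartz inequality go back to \cite{Bo}.

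Section 2 collects estimates for $G(\eta)$, for the linear flow and for the normal form. Sections 3, 4 and 5 contain the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\section{Preliminary Estimates}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$. For a time interval $I$, we abbreviate $L^p(I\times\R^2)$ to $L^p(I)$. We fix an even function $\chi\in C_0^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and we set
\[
P_{\le r}=\chi(|D|/r),\qquad \varphi_k(\xi)=\chi(2^{-k}|\xi|)-\chi(2^{1-k}|\xi|).
\]

We use the Taylor expansion $G(\eta)=\sum_jG_j(\eta)$ of \cite{CS}, \cite{CSS}. Its first terms are
\[
G_0\psi=|D|\psi,\qquad G_1(\eta)\psi=-\operatorname{div}(\eta\nabla\psi)-|D|(\eta|D|\psi).
\]
In general, $G_j(\eta)\psi$ is a finite linear combination of expressions obtained from $\partial_l\psi$ or $|D|\psi$ by $j$ multiplications by $\eta$ and $j$ applications of $\partial_1$, $\partial_2$ or $|D|$.

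\begin{lemma}\label{LDN}
Let $\eta,\Lambda\psi\in H^{30}(\R^2)$ and $\gamma=\|\nabla\eta\|_{W^{2,\infty}}\le1/8$. Put $\Phi(x,z)=\phi(x,z+\eta(x))$ for $z<0$.
\begin{enumerate}
\item[(i)] We have $\nabla\phi\in H^2(\Omega)$, $\|\nabla\phi\|_{L^2(\Omega)}\sim\|\Lambda\psi\|_2$ and $\|\Lambda^{-1}G(\eta)\psi\|_2\lesssim\|\Lambda\psi\|_2$. The map $(\nabla\eta,\Lambda\psi)\mapsto\nabla\Phi$ is continuous from $L^\infty\times L^2$ to $L^2(\R^3_-)$.
\item[(ii)] For $0\le n\le20$,
\[
\Big\|G(\eta)\psi-\sum_{j\le n}G_j(\eta)\psi\Big\|_{H^{3/2}}\lesssim\gamma^{n+1}\|\Lambda\psi\|_{H^2}.
\]
\item[(iii)] $\|\partial_2\psi-B\partial_2\eta\|_{H^{-2}}\lesssim\|\partial_2\phi\|_{L^2(\Omega)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For complex $s$ with $|s|\gamma\le1/4$, consider in $\R^3_-$ the problem
\[
\operatorname{div}(\mathcal A_s\nabla\Phi_s)=0,\quad \Phi_s|_{z=0}=\psi,\qquad
\mathcal A_s=\begin{pmatrix}I&-s\nabla\eta\\-s\nabla\eta^T&1+s^2|\nabla\eta|^2\end{pmatrix}.
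\]
Since $|\mathcal A_s-I|\le5/16$, the Lax--Milgram lemma gives a solution. It is holomorphic in $s$, it depends continuously on $(\nabla\eta,\Lambda\psi)$ in the stated norms, and $\Phi_1=\Phi$. Difference quotients in $x$ give
\[
\|\nabla\Phi_s\|_{L^2_zH^k_x}\lesssim\|\Lambda\psi\|_{H^k},\qquad k=0,1,2.
\]
The derivatives in $z$ are recovered from the equation. The lower bound for $\|\nabla\Phi\|_{L^2}$ is Dirichlet's principle. The formula
\[
\langle G(s\eta)\psi,f\rangle=\int_{\R^3_-}\mathcal A_s\nabla\Phi_s\cdot\nabla(e^{z|D|}f)\,dx\,dz
\]
extends $G(s\eta)\psi$ holomorphically in $s$, with $\|\Lambda^{-1}G(s\eta)\psi\|_{H^k}\lesssim\|\Lambda\psi\|_{H^k}$. This proves (i), and (ii) follows from Cauchy's estimates.

For (iii), let $f\in C_0^\infty(\R^2)$ and
\[
h(x,y)=\frac{f(x)}{1+|\nabla\eta(x)|^2}\,(y-\eta(x))\,\chi(y-\eta(x)).
\]
On the surface, $h=0$ and $\nabla h\cdot(-\nabla\eta,1)=f$. Also $\|\Delta h\|_{L^2(\Omega)}\lesssim\|f\|_{H^2}$. Since $\partial_2\phi$ is harmonic, Green's formula gives
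\[
\int(\partial_2\psi-B\partial_2\eta)f\,dx=\int_\Omega\partial_2\phi\,\Delta h\,dx\,dy,
\]
and (iii) follows.
\end{proof}

Next we turn to the group $U(t)=e^{-it\Lambda}$. For $0<\delta\le1$ we put
\[
[f]_\delta=\|f\|_2+\delta^{-1}\|\partial_2f\|_2.
\]
H\"older's inequality with the weight $1+|\xi_2|/\delta$ gives
\begin{equation}\label{thin}
\|\widehat f\,\|_{L^1_{\xi_2}L^2_{\xi_1}}\lesssim\delta^{1/2}[f]_\delta,\qquad
\|\widehat f\,\|_{L^{4/3}_{\xi_2}L^2_{\xi_1}}\lesssim\delta^{1/4}[f]_\delta.
\end{equation}
By the spectrum of a function we mean the support of its Fourier transform in $x$.

\begin{lemma}\label{LS}\hfill
\begin{enumerate}
\item[(i)] Suppose that $(\partial_t+i\Lambda)w=F+F'$ on $I=[0,L]$, that $w(0)=f$, and that all these functions have spectrum in $\{|\xi|\le r\}$. Then $\|U(t)f\|_{L^4(I)}\lesssim r^{3/8}\|f\|_2$, and $e=w-U(t)f$ satisfies
\[
\|e\|_{L^\infty_tL^2_x}+r^{-3/8}\|e\|_{L^4(I)}\lesssim r^{3/8}\|F\|_{L^{4/3}(I)}+\|F'\|_{L^1_tL^2_x}.
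\]
\item[(ii)] If moreover $r,L\ge1$, then $\|U(t)f\|_{L^4(I)}\lesssim r^{3/16}(\delta^2L)^{1/8}[f]_\delta$.
\item[(iii)] Suppose that $f$ and $g$ have spectra in two rectangles not containing $0$. Suppose that the values of $\partial_{\xi_1}|\xi|^{1/2}$ on the first rectangle differ by at least $\kappa$ from its values on the second. Then
\[
\|U(t)f\cdot U(t)g\|_{L^2(\R\times\R^2)}\lesssim(\delta/\kappa)^{1/2}[f]_\delta\|g\|_2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The Hessian of $|\xi|^{1/2}$ is nondegenerate, so on $|\xi|\sim1$ the kernel of $U(t)$ is $O(1/|t|)$. The Strichartz estimates \cite{KT} give (i) at these frequencies. The general case follows by scaling and summation over the dyadic frequencies $2^k\lesssim r$.

For (ii), consider first the part of $f$ with $|\xi_1|<2|\xi_2|$. By (i), its contribution is at most a constant times
\[
\sum_k2^{3k/8}\min\{1,\delta2^{-k}\}[f]_\delta\lesssim\delta^{3/8}[f]_\delta.
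\]
In the region $|\xi_1|\ge2|\xi_2|$, $|\xi_1|\sim2^k$, we have
\[
\big|\partial_{\xi_1}^2|\xi|^{1/2}\big|=\frac{\xi_1^2-2\xi_2^2}{4|\xi|^{7/2}}\sim2^{-3k/2}.
\]
For fixed $\xi_2$, van der Corput's lemma and \cite{KT} give the one-dimensional estimate $L^2\to L^8_tL^4_{x_1}$ with constant $O(2^{3k/16})$. We sum in $k$ and use H\"older's inequality in $t$, the Hausdorff--Young inequality in $x_2$, and Minkowski's inequality. This bounds the remaining contribution by a constant times $r^{3/16}L^{1/8}\|\widehat f\,\|_{L^{4/3}_{\xi_2}L^2_{\xi_1}}$, and \eqref{thin} gives (ii).

For (iii), fix the second frequency $\xi_2$ of $f$. The map
\[
(\xi_1,\xi')\mapsto\big(\xi+\xi',\,|\xi|^{1/2}+|\xi'|^{1/2}\big)
\]
has Jacobian at least $\kappa$ in absolute value. It is injective, since for fixed $\xi+\xi'$ its last component is strictly monotone on the interval of admissible $\xi_1$. By Plancherel's theorem, this value of $\xi_2$ contributes $O(\kappa^{-1/2}\|\widehat f(\cdot,\xi_2)\|_{L^2}\|g\|_2)$. We integrate in $\xi_2$ and use \eqref{thin}.
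\end{proof}

The last lemma concerns the symbols of the normal form. For $\zeta_1,\zeta_2,\zeta_3\in\R^2$ with $\zeta_1+\zeta_2+\zeta_3=0$, and for any choice of signs, put
\[
\Gamma_{ab}=\frac{\zeta_a\cdot\zeta_b+|\zeta_a||\zeta_b|}{|\zeta_a|^{1/2}|\zeta_b|^{1/2}}\quad(a\ne b),\qquad
\Theta=\pm|\zeta_1|^{1/2}\pm|\zeta_2|^{1/2}\pm|\zeta_3|^{1/2}.
\]

\begin{lemma}\label{LNF}
As a function of $(\zeta_1,\zeta_2)$, the symbol $\Theta^{-1}\Gamma_{ab}\prod_{l=1}^3\varphi_{k_l}(\zeta_l)$ is the Fourier transform of a function whose $L^1(\R^4)$ norm is $O(\max_l2^{k_l/2})$.
\end{lemma}

\begin{proof}
The $L^1$ norm in question is invariant under linear changes of the frequency variables. By symmetry and scaling we may therefore assume $k_1\le k_2\le k_3=0$. Then $|\zeta_2|\sim|\zeta_3|\sim1$ on the support.

For $p,q>0$ we have $\sqrt p+\sqrt q-\sqrt{p+q}\ge\frac12\sqrt{\min\{p,q\}}$. With the triangle inequality this gives $|\Theta|\ge\frac12\min_l|\zeta_l|^{1/2}$. So the symbol is smooth, and we only need to consider small $\epsilon=2^{k_1}$.

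Write $\zeta_1=\epsilon\zeta$. It suffices to bound all derivatives of the symbol in $(\zeta,\zeta_2)$, uniformly in $\epsilon$. The function $\epsilon^{-1/2}\Gamma_{ab}$ and its derivatives are bounded. This follows from homogeneity for $\Gamma_{12}$ and $\Gamma_{13}$, while $\Gamma_{23}$ is smooth and vanishes at $\zeta_1=0$. If the last two signs in $\Theta$ agree, then $\Theta^{-1}$ and its derivatives are bounded. If they differ, then
\[
\epsilon^{-1/2}\Theta=\pm|\zeta|^{1/2}+O(\epsilon^{1/2})
\]
together with all derivatives, so $\epsilon^{1/2}\Theta^{-1}$ and its derivatives are bounded.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We may take $t_0=0$. Let $\sigma>0$ be a small absolute constant, and put
\[
\lambda=\delta^{-\sigma},\qquad N\ge31+20/\sigma,\qquad C_0\ge1/\sigma.
\]
Then $M\le\lambda$. In this section, $X\les Y$ and $X=O(Y)$ mean that $|X|\le C\lambda^mY$, where $m$ is an absolute constant \emph{independent of $\sigma$, $N$ and $C_0$}, and $C$ depends only on $\sigma$ and $N$. For instance, $M\les1$ and $\log(1/\delta)\les1$.

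Only finitely many exponents $m$ occur. We first choose $\sigma$ so small that each $m\sigma$ is much smaller than $\theta$. We then fix $N$. Finally we take $C_0$ large, which makes $\delta\le2^{-C_0}$ as small as needed. By \eqref{hyp} and interpolation,
\begin{equation}\label{slope}
\|\eta\|_{W^{3,\infty}}\lesssim\|\eta\|_\infty^{1/2}M^{1/2}.
\end{equation}
So Lemma \ref{LDN} applies at all times. In particular, $\|G(\eta)\psi\|_{H^{3/2}}+\|J\|_{H^{3/2}}\les1$.

We shall work with
\[
v=Pu,\qquad P=P_{\le\lambda}-P_{\le\delta^{20}}.
\]
The rest of $u$ is negligible in the sense that
\begin{equation}\label{tails}
\|u-P_{\le\lambda}u\|_{H^{30}}+\|P_{\le\delta^{20}}u\|_\infty+\|\partial_2(u-v)\|_2\les\delta^{20}.
\end{equation}

\subsection{Reduction to three estimates}
We claim that it suffices to prove
\begin{gather}
\sup_{[0,T]}\|\partial_2v(t)-U(t)\partial_2v(0)\|_2\le\delta/10,\label{E1}\\
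\sup_{[0,T]}\|B\partial_2\eta\|_2\les\delta^{3/2},\label{E2}\\
\int_0^T\!\!\int\eta J\,dx\,dt\ge-C\lambda^m\delta^{2\theta}.\label{E3}
\end{gather}
Indeed, let $g=\partial_2v(0)$, so that $\|g\|_2\ge9\delta/10$ by \eqref{tails}. We have
\[
2\|\im U(t)g\|_2^2=\|g\|_2^2-\re\int(U(t)g)^2\,dx
\]
and
\[
\Big|\int_0^T\!\!\int(U(t)g)^2\,dx\,dt\Big|\lesssim\int|\xi|^{-1/2}|\widehat g|^2\,d\xi\lesssim M^{1/2}\|g\|_2^{3/2}.
\]
The last quantity is much smaller than $T\|g\|_2^2$. Hence $\int_0^T\|\im U(t)g\|_2^2\,dt\ge\delta^2T/4$, and \eqref{E1} gives
\[
\int_0^T\|\partial_2\im v\|_2^2\,dt\ge\delta^2T/10.
\]
On the other hand, Lemma \ref{LDN}(iii) and \eqref{E2} give
\[
\|\partial_2\im v\|_2=\|P\Lambda\partial_2\psi\|_2\les\|\partial_2\psi\|_{H^{-2}}\les\|\partial_2\phi\|_{L^2(\Omega)}+\delta^{3/2}.
\]
It follows that $\delta^\theta=\delta^2T\les\int_0^T\|\partial_2\phi\|_{L^2(\Omega)}^2\,dt$. Together with \eqref{E3}, this yields
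\[
\int_0^TS\,dt\ge C^{-1}\lambda^{-m}\delta^\theta-C\lambda^m\delta^{2\theta}\ge\delta^{1+\theta}=\delta^3T,
\]
which is the assertion of the theorem.

\subsection{The equation for $v$}
Write $f^+=f$ and $f^-=\bar f$. An \emph{admissible operator} of degree $j$ is a map
\begin{equation}\label{adm}
f\mapsto\sum_{\iota\in\{+,-\}^j}\int\prod_{l=1}^jf^{\iota_l}(x+h_l)\,d\mu_\iota(h_1,\dots,h_j),
\end{equation}
where the measures $\mu_\iota$ have total variation $\les1$. Its integral in $x$ is called an \emph{admissible form}. The associated multilinear maps obey the Leibniz rule, and they obey H\"older's inequality with constants $\les1$. Products and compositions of admissible operators are admissible. On functions with spectrum in $\{|\xi|\le C\lambda\}$, the multipliers $\partial_l$, $|D|$, $\Lambda$ and $\partial_l\Lambda^{-1}$ are admissible, because they are homogeneous of positive degree.

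For a general function $f=\eta+i\Lambda\psi$, define
\begin{align*}
J_2(\psi)&=|\nabla\psi|^2-(|D|\psi)^2,&
Q(f)&=G_1(\eta)\psi-\tfrac i2\Lambda J_2(\psi),\\
F_3(f)&=\tfrac14\int\eta J_2(\psi)\,dx,&
F_4(f)&=-\tfrac12\int\eta\,|D|\psi\,\big(G_1(\eta)\psi+\nabla\eta\cdot\nabla\psi\big)\,dx.
\end{align*}
Thus $Q$ is the quadratic part of the equation for $u$, while $F_3$ and $F_4$ are the cubic and quartic parts of $\frac14\int\eta J$.

We claim that at any time at which
\begin{equation}\label{sup}
\|v\|_\infty\le\lambda^2\delta^{1/2},
\end{equation}
we have $\|B\|_\infty\les\delta^{1/2}$ and
\begin{gather}
(\partial_t+i\Lambda)v=PQ(v)+\mathcal C(v)+O_{L^2}(\delta^{10}),\label{veq}\\
\frac14\int\eta J\,dx=F_3(v)+F_4(v)+O\big(\delta^{1/2}\|v\|_4^4+\delta^{10}\big).\label{Jexp}
\end{gather}
Here $\mathcal C$ is a finite sum of admissible operators of degree at least three, and all terms in \eqref{veq} have spectrum in $\{|\xi|\le2\lambda\}$.

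To see this, note that $\|\nabla\eta\|_{W^{2,\infty}}\les\delta^{1/2}$ by \eqref{tails} and \eqref{sup}. We use Lemma \ref{LDN}(ii) with $n=20$, and we expand $(1+|\nabla\eta|^2)^{-1}$ up to order $20$. This expresses $G(\eta)\psi$ and $J$ as fixed polynomials in $u$, up to $O_{L^2}(\delta^{10})$.

These polynomials are Lipschitz from the ball of radius $M$ in $H^{30}$ into $H^2$, with constant $\les1$. By \eqref{tails} we may therefore replace $u$ by $P_{\le\lambda}u=v+P_{\le\delta^{20}}u$, after which they are admissible. Since $H^{3/2}\subset L^\infty$, this already gives the bound for $B$. In a nonlinear term containing $P_{\le\delta^{20}}u$, we estimate that factor in $L^\infty$ and one other factor in $L^2$, or two other factors in the case of a form. Such a term is $O(\delta^{20})$. Finally, an admissible form of degree at least five in $v$ is $O(\delta^{1/2}\|v\|_4^4)$. This proves \eqref{veq} and \eqref{Jexp}.

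\subsection{Case $\|\partial_2u(0)\|_2>\delta$}
Here $\delta=M^{-C_0}$. Thus $\|\eta\|_\infty\le\delta^{40}$, and $\|\eta\|_{W^{3,\infty}}\les\delta^{20}$ by \eqref{slope}. Since $T\le\delta^{-2}$, the estimates \eqref{E2} and \eqref{E3} are immediate.

Lemma \ref{LDN}(ii) gives $\|\partial_t\eta-|D|\psi\|_\infty\les\delta^{20}$, and the second equation in \eqref{WW} gives $\|\partial_tP|D|\psi\|_\infty\les1$. Integrating $P\partial_t\eta$ over $[t,t+\delta^{20}]$, we find that $\|P|D|\psi(t)\|_\infty\les\delta^{20}$. On frequencies $|\xi|\ge\delta^{20}$, the operator $\Lambda^{-1}$ has norm $\lesssim\delta^{-10}$ in $L^\infty$. Hence $\|v\|_\infty\les\delta^{10}$. So \eqref{veq} holds with right-hand side $O_{L^2}(\delta^{10})$, and \eqref{E1} follows from Duhamel's formula.

\subsection{Case $\|\partial_2u(0)\|_2=\delta$: dispersive bounds}
This case occupies the rest of the section. Let $[0,T']\subset[0,T]$ be the largest interval starting at $0$ on which $\|\partial_2v\|_2\le2\delta$. On this interval $[v]_\delta\le M+2$. By \eqref{thin} we get $\|v\|_\infty\lesssim\lambda^{1/2}\delta^{1/2}(M+2)$, so \eqref{sup} holds.

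Let $\mathcal V$ be the space of $L^2$ functions with spectrum in $\{\delta^{20}\le|\xi|\le10\lambda\}$. There are an admissible quadratic operator $\cB$, with output spectrum in $\{|\xi|\le2\lambda\}$, and a real admissible cubic form $\cE$ such that
\begin{equation}\label{homol}
d\cB(f)[-i\Lambda f]+i\Lambda\cB(f)=-PQ(f),\qquad d\cE(f)[-i\Lambda f]=F_3(f)
\end{equation}
for all $f\in\mathcal V$. Here $d$ denotes the real differential.

Indeed, take $\eta$ and $\Lambda\psi$ as variables, with input frequencies $\zeta_1,\zeta_2$ and output frequency $-\zeta_3$. Then $G_1(\eta)\psi$ has symbol $-|\zeta_3|^{1/2}\Gamma_{23}$, and $J_2(\psi)$ has symbol $-\Gamma_{12}$. After expressing $\eta$ and $\Lambda\psi$ through $f^\pm$, we solve \eqref{homol} by dividing each symbol by the corresponding $i\Theta$. The relevant frequencies are covered by $\lesssim\log^3(1/\delta)$ dyadic triples, so Lemma \ref{LNF} shows that $\cB$ and $\cE$ are admissible.

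Put $w=v+\cB(v)$. By \eqref{veq} and \eqref{homol},
\[
(\partial_t+i\Lambda)w=\mathcal C'(v)+O_{L^2}(\delta^{10}),
\]
where $\mathcal C'$ is again a finite sum of admissible operators of degree at least three. By \eqref{sup}, for $p=2,4$,
\[
\|w-v\|_p\les\delta^{1/2}\|v\|_p,\qquad\|\partial_2(w-v)\|_p\les\delta^{1/2}\|\partial_2v\|_p.
\]
In particular $[w]_\delta\les1$.

Let $I=[t_1,t_2]\subset[0,T']$ have length at most $L$, where $1\le L\le T$, and put $D_I=\|v\|_{L^4(I)}$. Then
\[
\|\mathcal C'(v)\|_{L^{4/3}(I)}\les D_I^3,\qquad
\|\partial_2\mathcal C'(v)\|_{L^{4/3}(I)}\les D_I^2\|\partial_2v\|_{L^4(I)}.
\]
Lemma \ref{LS}(i) gives
\begin{equation}\label{near}
\|v-U(t-t_1)w(t_1)\|_{L^4(I)}\les D_I^3+\delta^{1/2}D_I+\delta^8.
\end{equation}
Hence $D_I\les(\delta^2L)^{1/8}+D_I^3$ by Lemma \ref{LS}(ii). Since $\delta^2L\le\delta^\theta$, continuity in $t_2$ yields
\begin{equation}\label{DI}
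D_I\les(\delta^2L)^{1/8}.
\end{equation}

Now apply Lemma \ref{LS}(i) to $\partial_2w$ on $I=[0,T']$, where $D_I^2\les\delta^{\theta/4}$. We first obtain $\|\partial_2v\|_{L^4(I)}\les\delta$, and then
\[
\|\partial_2v(t)-U(t)\partial_2v(0)\|_2\les\delta^{1+\theta/4}.
\]
It follows that $T'=T$ and that \eqref{E1} holds. Since $\|B\|_\infty\les\delta^{1/2}$ and $\|\partial_2\eta\|_2\le3\delta$, so does \eqref{E2}. We also apply Lemma \ref{LS}(i) to $P_{\le r}w$ for $r\le1$. With norms taken over $[0,T]\times\R^2$, we have obtained
\begin{equation}\label{global}
\|v\|_{L^4}\le1,\qquad\|\partial_2v\|_{L^4}\les\delta,\qquad\|P_{\le r}v\|_{L^4}\les r^{3/8}+\delta^{1/2}.
\end{equation}

\subsection{Decomposition into packets}
It remains to prove \eqref{E3}. By \eqref{veq} and \eqref{homol},
\[
\frac d{dt}\cE(v)=F_3(v)+d\cE(v)[PQ(v)]+O\big(\delta^{1/2}\|v\|_4^4+\delta^{10}\big).
\]
Also $\cE(v)\les\|v\|_\infty\|v\|_2^2\les\delta^{1/2}$. So \eqref{Jexp} and \eqref{global} give
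\begin{equation}\label{quartic}
\frac14\int_0^T\!\!\int\eta J\,dx\,dt=\int_0^TH(v)\,dt+O(\delta^{1/2}),
\end{equation}
where $H$ is the admissible quartic form
\[
H(f)=F_4(f)-d\cE(f)[PQ(f)].
\]

Set $\alpha=\delta^{2\theta}$ and $\rho=\alpha^{10}=\delta^{1/50}$. Choose $\beta\in C_0^\infty(-1,1)$ with $\sum_j\beta(\cdot-j)=1$, and define
\[
v_j=\beta(D_1/\rho-j)\,\chi(D_2/\rho)\,v,\qquad j\in\mathcal J=\{j\in\Z:\alpha^3\le|j|\rho\le3\lambda\}.
\]
Interpolation between $L^2\to\ell^2L^2$ and $L^\infty\to\ell^\infty L^\infty$ gives
\begin{equation}\label{l4}
\sum_j\|v_j\|_{L^4}^4\lesssim\|v\|_{L^4}^4\le1.
\end{equation}
The difference $v-\sum_{\mathcal J}v_j$ is the sum of $(1-\chi(D_2/\rho))v$ and of a term with spectrum in $\{|\xi|\le2\alpha^3\}$. The multiplier defining the latter is a product of functions of one variable with bounded total variation, so it is uniformly bounded on $L^4$. By \eqref{global},
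\[
\Big\|v-\sum_{\mathcal J}v_j\Big\|_{L^4}\les\delta/\rho+\alpha^{9/8}+\delta^{1/2}\les\alpha.
\]
We may therefore replace $v$ by $\sum_{\mathcal J}v_j$ in $\int_0^TH(v)\,dt$, at the cost of $O(\alpha)$.

Next we show that separated packets interact weakly:
\begin{equation}\label{bil}
\sup_{h\in\R^2}\|v_j\,v_{j'}(\cdot+h)\|_{L^2([0,T])}\les\delta^{1/8}\qquad\text{if }|j-j'|\ge3.
\end{equation}
On the rectangle $|\xi_1-j\rho|\le\rho$, $|\xi_2|\le2\rho$, the function $\partial_{\xi_1}|\xi|^{1/2}$ differs from $\operatorname{sgn}(\xi_1)/(2|\xi_1|^{1/2})$ by at most $C\rho^2\alpha^{-15/2}=C\rho\alpha^{5/2}$. Hence Lemma \ref{LS}(iii) applies with $\kappa\sim\rho\lambda^{-3/2}$.

Divide $[0,T]$ into at most $\delta^{-1/2}$ intervals $I$ of length at most $\delta^{-3/2}$. On each of them $D_I\les\delta^{1/16}$ by \eqref{DI}. By \eqref{near}, $v$ differs in $L^4(I)$ from the free wave $U(t-t_1)w(t_1)$ by $O(\delta^{1/8}D_I+\delta^8)$. Therefore
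\[
\|v_j\,v_{j'}(\cdot+h)\|_{L^2(I)}^2\les\delta/\rho+\delta^{1/4}D_I^4.
\]
Since $\sum_ID_I^4\le1$ and $\delta^{1/2}/\rho\le\delta^{1/4}$, summation over $I$ proves \eqref{bil}.

We now group the packets. Let $n=\lceil1/\alpha\rceil$. By \eqref{l4} and the pigeonhole principle, there is an integer $j_0$ such that
\begin{equation}\label{edges}
\sum_{\operatorname{dist}(j,\,j_0+n\Z)\le2}\|v_j\|_{L^4}^4\lesssim\alpha.
\end{equation}
Cut $\mathcal J$ into blocks $\mathcal J_l=\mathcal J\cap[j_0+ln,\,j_0+(l+1)n)$, and put $A_l=\sum_{j\in\mathcal J_l}v_j$. Expand $H(\sum_{\mathcal J}v_j)$ by means of \eqref{adm} into terms indexed by quadruples in $\mathcal J^4$. The quadruples contained in a single block add up to $\sum_lH(A_l)$. The others are of two kinds.

If two of the indices differ by at least $3$, then the time integral of the term is $O(\delta^{1/8})$, by \eqref{bil} and \eqref{l4}. There are $O(\rho^{-4})$ such terms, and $\rho^{-4}\delta^{1/8}=\delta^{9/200}\le\alpha$.

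Otherwise the quadruple has diameter at most $2$ and meets two blocks. Then all its indices are within distance $2$ of $j_0+n\Z$, and each index belongs to a bounded number of such quadruples. By H\"older's inequality and \eqref{edges}, these terms contribute $O(\alpha)$ in total. We conclude that
\begin{equation}\label{blocks}
\int_0^TH(v)\,dt=\sum_l\int_0^TH(A_l)\,dt+O(\alpha).
\end{equation}

\subsection{The sign of a single packet}
Each nonzero $A_l(t)$ satisfies the hypothesis of the following claim.

\begin{claim}
Let $A\in L^2(\R^2)$ have spectrum in $\{|\xi-(k,0)|\le4\alpha^9\}$, where $\alpha^3\le|k|\le3\lambda$. Then, with $p=\chi(2k/\lambda)\ge0$,
\[
H(A)=\frac{1+p}{16}\,k^2\|A\|_4^4+O(\alpha^7\|A\|_4^4).
\]
\end{claim}

Assume the claim for the moment. By \eqref{l4},
\[
\sum_l\|A_l\|_{L^4}^4\le n^3\sum_j\|v_j\|_{L^4}^4\lesssim\alpha^{-3}.
\]
So the errors in the claim add up to $O(\alpha^4)$, while the main terms are nonnegative. Then \eqref{quartic} and \eqref{blocks} give \eqref{E3}, and Theorem \ref{T1} follows.

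\begin{proof}[Proof of the Claim]
By the reflection $x_1\mapsto-x_1$ we may assume that $k>0$. Put $\omega=\sqrt k$ and $A=a+ib$ with $a,b$ real. In this proof $\eta=a$ and $\psi=\Lambda^{-1}b$. For expressions linear in $A$, the sign $\simeq$ denotes equality up to $O(\alpha^7\|A\|_4)$ in $L^4$. For quadratic expressions it denotes equality up to $O(\alpha^7\|A\|_4^2)$ in $L^2$.

When one of the multipliers below acts on $A$ or on $A^2$, we may replace it by its value at $(k,0)$ or at $(2k,0)$, respectively. Indeed, the difference, cut off smoothly at scale $\alpha^9$, has a kernel of $L^1$ norm $\les\alpha^9k^{-1/2}\le\alpha^7$. For the same reason $\partial_1|A|^2\simeq0$. Thus
\[
|D|\psi\simeq\omega b,\qquad\nabla\psi\simeq(\omega a,0),\qquad\nabla\eta\simeq(-kb,0).
\]
Since $2a^2=|A|^2+\re A^2$ and $2ab=\im A^2$, we obtain
\begin{equation}\label{quad}
J_2(\psi)\simeq k\re A^2,\qquad G_1(\eta)\psi\simeq-\omega\,\partial_1(a^2)-\omega|D|(ab)\simeq0.
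\end{equation}
In particular,
\[
Q(A)\simeq-\tfrac i2\,k\,\Lambda\re A^2,\qquad PQ(A)\simeq p\,Q(A).
\]
The spectrum of $A^4$ does not contain $0$, so
\[
\int(\re A^2)^2\,dx=\int(\im A^2)^2\,dx=\tfrac12\|A\|_4^4.
\]
In the remaining identities between numbers we omit errors $O(\alpha^7\|A\|_4^4)$. First,
\begin{equation}\label{F4}
F_4(A)=-\frac12\int(\omega ab)(-k\omega ab)\,dx=\frac{k^2}{16}\|A\|_4^4.
\end{equation}

To compute the other part of $H$, we introduce the second harmonic of the Stokes wave,
\[
s=\eta_s+i\Lambda\psi_s,\qquad\eta_s=\frac k2\re A^2,\qquad\psi_s=\frac\omega2\im A^2,
\]
and the operator $\mathcal L=-i\Lambda+\omega^{-1}\partial_1$. Both $A$ and $s$ belong to $\mathcal V$. We have $\mathcal LA\simeq0$ and
\[
\mathcal Ls=\big(|D|\psi_s+\omega^{-1}\partial_1\eta_s\big)+i\Lambda\big(-\eta_s+\omega^{-1}\partial_1\psi_s\big)
\simeq\tfrac i2\,k\,\Lambda\re A^2\simeq-Q(A).
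\]
Since $\cE$ is translation invariant, \eqref{homol} gives $d\cE(f)[\mathcal Lf]=F_3(f)$ on $\mathcal V$. Differentiating this identity at $f=A$ in the direction $s$, we find
\[
d\cE(A)[\mathcal Ls]+d^2\cE(A)[s,\mathcal LA]=dF_3(A)[s].
\]
The second term on the left is an error term, by H\"older's inequality. Hence, by \eqref{quad},
\begin{align*}
-d\cE(A)[PQ(A)]&=p\,dF_3(A)[s]\\
&=\frac p4\int\eta_sJ_2(\psi)\,dx+\frac p2\int\psi_s\,G_1(\eta)\psi\,dx=\frac{p\,k^2}{16}\|A\|_4^4.
\end{align*}
Adding \eqref{F4} proves the claim.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Suppose that $u\not\equiv0$. By conservation of energy and Lemma \ref{LDN}(i),
\[
e_0=\inf_t\|u(t)\|_2>0.
\]
By \eqref{WW} and Lemma \ref{LDN}(ii), $u$ is uniformly Lipschitz in $t$ with values in $L^2$.

We may assume that $X$ is Lipschitz. Indeed, choose $R_0$ so that the $L^2$ norm of $u(t)$ outside the disc $|x-X(t)|\le R_0$ is at most $e_0/10$ for all $t$. Choose $h>0$ so that $\|u(t)-u(t')\|_2\le e_0/2$ for $|t-t'|\le h$. For such $t$ and $t'$ the two discs must intersect, so $|X(t)-X(t')|\le2R_0$. The piecewise linear interpolant of $X$ at the multiples of $h$ is thus Lipschitz, and it stays at bounded distance from $X$. Hence it also satisfies \eqref{compact}.

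Next we derive the local conservation of momentum. With $\mathbf e_2=(0,1,0)$, the field
\[
W=\partial_2\phi\,\nabla\phi-\tfrac12|\nabla\phi|^2\,\mathbf e_2
\]
is integrable and divergence free in $\Omega$. On the surface, $J=|\nabla\phi|^2-2B\,G(\eta)\psi$. Therefore
\[
G(\eta)\psi\,\partial_2\psi+\tfrac12J\,\partial_2\eta=W|_{y=\eta}\cdot(-\nabla\eta,1),
\]
and \eqref{WW} gives
\[
\partial_t(\eta\,\partial_2\psi)=W|_{y=\eta}\cdot(-\nabla\eta,1)-\tfrac12\partial_2(\eta^2+\eta J).
\]
For $a=a(x)\in C_0^\infty(\R^2)$, the divergence theorem yields
\begin{equation}\label{mom}
\frac d{dt}\int a\,\eta\,\partial_2\psi\,dx=\int_\Omega W\cdot\nabla a\,dx\,dy+\frac12\int\partial_2a\,(\eta^2+\eta J)\,dx.
\end{equation}
Taking $a=\chi(|x|/R)$ and letting $R\to\infty$, we see that $\int\eta\,\partial_2\psi\,dx$ is conserved. The same holds in the direction $x_1$. Our hypotheses are invariant under rotations, so we may choose the axes so that
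\begin{equation}\label{P2}
\int\eta\,\partial_2\psi\,dx=0\qquad\text{for all }t.
\end{equation}

Now let $a_R(x)=x_2\,\chi(|x|/R)$ and $\Pi_R=1-P_{\le1/R}$, and define
\[
I_R(t)=\int a_R(x-X(t))\,\eta\,\partial_2\psi\,dx,\qquad I_R'(t)=\int\eta\,\Pi_R\psi\,dx.
\]
For fixed $R$, both are bounded Lipschitz functions of $t$. Below, $o(1)$ denotes a quantity that tends to zero as $R\to\infty$, uniformly in $t$.

By \eqref{hyp}, the set in \eqref{compact} is relatively compact in $H^{N-1}$. By Lemma \ref{LDN}(i), the functions $\nabla\Phi(t,\cdot+X(t),\cdot)$ then form a relatively compact subset of $L^2(\R^3_-)$. Hence the integrals of $|W|$, $\eta^2$, $|\eta J|$ and $|\eta\,\partial_2\psi|$ over $|x-X(t)|>R$ are $o(1)$. The gradient of $a_R$ is uniformly bounded and equals $(0,1)$ for $|x|\le R$. By \eqref{P2}, the term in $dI_R/dt$ that contains the velocity of $X$ is therefore $o(1)$. So \eqref{mom} gives, for almost every $t$,
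\[
\frac{dI_R}{dt}=\int_\Omega(\partial_2\phi)^2\,dx\,dy-K+V+\frac12\int\eta J\,dx+o(1).
\]

Compactness also gives $\|P_{\le1/R}u\|_2=o(1)$. Since $\Lambda^{-1}G(\eta)\psi$ and $J$ are bounded in $L^2$,
\begin{align*}
\frac{dI_R'}{dt}&=\int G(\eta)\psi\;\Pi_R\psi\,dx-\int\big(\eta+\tfrac12J\big)\,\Pi_R\eta\,dx\\
&=2K-2V-\frac12\int\eta J\,dx+o(1).
\end{align*}
Thus
\[
\frac d{dt}\Big(I_R+\frac12I_R'\Big)=S+o(1).
\]
Averaging in time and then letting $R\to\infty$, we obtain
\begin{equation}\label{zero}
\lim_{t\to\infty}\frac1t\int_0^tS(t')\,dt'=0.
\end{equation}

On the other hand, the closure of the set in \eqref{compact} is compact in $H^1$ and does not contain $0$. A function $f\in H^1(\R^2)$ with $\partial_2f=0$ vanishes. Hence
\[
\delta_0=\min\Big\{M^{-C_0},\ \inf_t\|\partial_2u(t)\|_2\Big\}>0.
\]
We apply Theorem \ref{T1} at time $0$, then at the end of the resulting interval, and so on. Each interval has length at least one. We obtain times $t_j\to\infty$ with
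\[
\int_0^{t_j}S\,dt\ge\delta_0^3\,t_j.
\]
This contradicts \eqref{zero}. \qed

\section{Proof of Theorem \ref{T3}}

With $X(t)=bt$, the set in \eqref{compact} is contained in the compact set $\mathbf u(\T^d)$. So $u$ is localized. Let $M=2+\sup_t\|u(t)\|_{H^N}$. Since $u\not\equiv0$, Theorem \ref{T2} shows that the second inequality in \eqref{hyp} fails, which is the desired bound. \qed

\end{document}
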